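# Moment bounds for semialgebraic regions via Gaussian surface area

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider how far the probability of a region can exceed its Gaussian measure when the first $M$ moments are those of the multivariate normal distribution. For every semialgebraic region, the largest excess is asymptotically $\pi\Gamma/\sqrt{2M}$, where $\Gamma$ is the outer Gaussian surface area. The upper bound holds uniformly in the dimension, with remainder $O(M^{-1/2-c})$, for all regions defined by polynomials of total degree at most $M^c$. No smoothness or nondegeneracy of the boundary is required. The proof places Beurling's one-dimensional majorant across the boundary and locates the boundary through polynomials that are constant along random circles.

## 1. Introduction

In many problems of statistics and computing, a distribution is known only through its low-order moments, whereas the quantity of interest is the probability of a region. On the real line, the Chebyshev–Markov–Stieltjes inequalities give the exact range of this probability for a half-line. For the multivariate normal distribution, the question arises in the computation of Gaussian measures (Lasserre, 2017), in pseudorandomness (Diakonikolas, Kane and Nelson, 2010), and in testable learning (Gollakota, Klivans and Kothari, 2023). It is equivalent to finding a low-degree polynomial that majorizes the indicator of the region and has a small mean.

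Existing dimension-free bounds concern particular classes of regions. For $\{p>0\}$ with $p$ of degree $d$, Kane (2011a) gave the first bound for general $d$. The closest work to ours is Diakonikolas and Kane (2026). They prove that $\tilde O(d^2/\epsilon^2)$ moments determine the probability up to $\epsilon$, and sketch a refinement to $O(d^2\log^2(2d)/\epsilon^2)$. Klivans, Stavropoulos and Vasilyan (2026) treat regions of low intrinsic dimension. These bounds depend on the degree or the intrinsic dimension, and they do not identify the error for a given region.

Geometry suggests what the answer should be. If the polynomial need not be a majorant, degree $\tilde O(\Gamma^2/\epsilon^2)$ suffices for every region of Gaussian surface area $\Gamma$ (Klivans, O'Donnell and Servedio, 2008; Pesenti, Slot and Wiedmer, 2026). For majorants this is false in general: the finite support of a cubature formula has surface area zero and can carry all the mass. To our knowledge, it has not been known whether surface area controls the error for regions defined by polynomial inequalities, uniformly in the dimension. In this paper, we show that it does, and we find the constant.

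Section 2 states the results and explains the method, and Section 3 gives examples. Section 4 proves the dimension-free upper bound. Section 5 proves the matching lower bound for a fixed region. Four technical proofs are placed in the Supplementary Material.

## 2. Bounding the probability of a region via moments

### 2.1 Problem setting

Let $\gamma$ be the standard normal distribution on $\mathbb R^n$, with density $\varphi$. For a Borel set $S$, define
$$\mathcal E_M(S)=\sup_\nu\nu(S)-\gamma(S),$$
where $\nu$ ranges over the probability measures whose moments of total degree at most $M$ agree with those of $\gamma$. The Gaussian moment vector is an interior point of the moment space, so duality (Isii, 1962) gives
$$\mathcal E_M(S)=\inf\Big\{\int(Q-1_S)\,d\gamma\ :\ Q\ge 1_S,\ Q\text{ a polynomial of degree}\le M\Big\}.\tag{1}$$

We say that $S$ has *complexity* at most $d$ if membership in $S$ depends only on the signs, in $\{-1,0,1\}$, of nonconstant polynomials $p_1,\dots,p_s$ with $\sum_i\deg p_i\le d$.

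Let $\Sigma$ be the set of points of $Z=\{p_1\cdots p_s=0\}$ near which $Z$ is a smooth hypersurface and the signs are constant on $Z$ and on each of its two sides. By semialgebraic stratification, $Z\setminus\Sigma$ has dimension at most $n-2$. For $x\in\Sigma\cap\bar S$, let $N(x)\in\{0,1,2\}$ be the number of sides not contained in $S$, and put $N=0$ elsewhere. The *outer Gaussian surface area* is
$$\Gamma(S)=\int_\Sigma N\varphi\,d\mathcal H^{n-1}.$$
If $S$ is the closure of its interior, this is the usual Gaussian surface area. A sheet of zero thickness is counted twice.

### 2.2 Our results

**Theorem 2.1.** *There are absolute constants $c,C>0$ such that, for all $n$ and $M$ and every $S\subset\mathbb R^n$ of complexity at most $M^c$,*
$$\mathcal E_M(S)\le\frac{\pi\,\Gamma(S)}{\sqrt{2M}}+CM^{-1/2-c}.$$

**Theorem 2.2.** *For every semialgebraic $S\subset\mathbb R^n$,*
$$\lim_{M\to\infty}\sqrt M\,\mathcal E_M(S)=\frac{\pi}{\sqrt2}\,\Gamma(S).$$

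**Corollary 2.3.** *Suppose that $S$ has complexity at most $d$ and that $\Gamma(S),\Gamma(S^c)\le\Gamma$, where $\Gamma\ge1$. For $0<\epsilon<1$, there are polynomials $Q_-\le1_S\le Q_+$ of degree $O(\Gamma^2/\epsilon^2+d^{1/c})$ with $\int(Q_+-Q_-)\,d\gamma\le\epsilon$.*

*Proof.* Apply Theorem 2.1 and (1) to $S$ and $S^c$. ∎

### 2.3 Preview of the theory

On the real line, $M$ Gaussian moments control the frequencies up to about $\sqrt{2M}$. The best majorant of a step with that bandwidth exceeds the step by $\pi/\sqrt{2M}$ in integral. We use this majorant in a polynomial coordinate $t$ that behaves like a signed distance.

The difficulty is to say where the steps are. The boundary may consist of arbitrarily close sheets, and the description of their positions must vary slowly with the point.

We therefore use the circles of Kane (2011b). For $z=(x,y)\in\mathbb R^{2n}$, put
$$z_\theta=(x_\theta,y_\theta)=(x\cos\theta+y\sin\theta,\ y\cos\theta-x\sin\theta).$$
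The values of $t$ at which a circle meets $S$ are described by polynomials attached to the circle as a whole. These polynomials vary quickly only on a small set of circles, and a typical circle spends little time near the boundary. The two small factors multiply, which makes the exceptional set negligible.

The surface area enters as follows. An *exit* is an angle $\theta$ in the closure of $\{\theta':x_{\theta'}\in S\}$, together with a direction in which $x_{\theta'}$ immediately lies outside $S$. Let $z$ be standard normal, and let $\mathbf n$ be a unit normal of $\Sigma$. For $\psi\ge0$, the Kac–Rice formula (Azaïs and Wschebor, 2009) gives
$$\frac1{2\pi}E\sum_{\rm exits}\psi(z_\theta)=\int_\Sigma N(x)\,E_y\big[|\mathbf n\cdot y|\,\psi(x,y)\big]\varphi(x)\,d\mathcal H^{n-1}(x).\tag{2}$$
Almost every circle has at most $4d$ exits. Taking $\psi=1$ shows that $\Gamma(S)\le d$.

## 3. Examples

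For $S=[0,\infty)$ and $M=4k$, the Chebyshev–Markov–Stieltjes bound is attained by Gauss–Hermite quadrature. It equals $4^k/\{2(2k+1)\binom{2k}{k}\}$, which can be compared with our formula.

| $M$ | 4 | 20 | 100 |
|---|---|---|---|
| exact $\mathcal E_M(S)$ | 0.333 | 0.185 | 0.0873 |
| $\pi\Gamma(S)/\sqrt{2M}$ | 0.443 | 0.198 | 0.0886 |

For a polyhedron with nonempty interior and $k$ facets, Nazarov's bound gives $\Gamma\le\sqrt{2\log k}+2$ (see Klivans, O'Donnell and Servedio, 2008). Thus the error is at most $(1+o(1))\pi\sqrt{(\log k)/M}$ as $k\to\infty$ with $k\le M^c$.

For a convex body, $\Gamma\le4n^{1/4}$ (Ball, 1993). Hence a convex body of complexity $d$ has a majorant of error $\epsilon$ and degree $O(\sqrt n/\epsilon^2+d^{1/c})$.

For an arbitrary Boolean combination of polynomial inequalities, the main term is $O(d/\sqrt M)$, with no logarithmic factor. It is smaller whenever the region has small surface area.

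## 4. Dimension-free theory for regions of low complexity

We put
$$m=\lfloor M/2\rfloor,\qquad B=\sqrt m,\qquad R=\lfloor B^\kappa\rfloor,$$
$$J=R^4,\qquad L=B/J,\qquad\lambda=B/R^{11},\qquad\delta=R^{-5},\qquad\Omega=2(1-3/R)B.$$
The absolute constant $\kappa>0$ is so small that every factor written $R^{O(1)}$ below is at most $B^{1/1000}$. We may assume that $B$ exceeds an absolute constant. By taking $c$ small, we may also assume that $(2d)^{C_0}\le R$, where $C_0\ge2$ is fixed in Section 4.4. A quantity is *negligible* if it is $O(B^{-1-1/300})$. All implied constants are absolute.

Two standard facts are used for polynomials of degree $D$ in normal variables. Hypercontractivity gives $\|P\|_q\le(q-1)^{D/2}\|P\|_2$ for $q\ge2$. For a nonzero polynomial $W\ge0$, Carbery and Wright (2001) give
$$\gamma(W\le\epsilon\,EW)\le CD\,\epsilon^{1/D}.\tag{3}$$

### 4.1 Slowly varying functions

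Tensors carry the Hilbert–Schmidt norm. For a smooth scalar or vector function $F$, define pointwise
$$[F]=\sum_{j\ge1}\frac{|\nabla^jF|}{j!\,L^j}.$$
By the Leibniz rule, $|F|+[F]$ is submultiplicative. In this subsection, $\nu$ is any measure matching $M$ moments, in any dimension.

**Lemma 4.1.** *Let $F$ be a complex polynomial of degree at most $4R$ satisfying, at every point,*
$$\operatorname{Re}F\ge0,\qquad[F]\le\operatorname{Re}F+(1-1/R)J.$$
*Then*
$$\Big|\int e^{-2F}d(\nu-\gamma)\Big|\le100\sqrt J\,(3m)^{2R}\,\|F\|_2\,e^{-R^3}.$$

*Proof.* See Section A.1. ∎

As in Diakonikolas and Kane (2026), we collect all derivatives of a polynomial in one vector, $\mathcal J_\mu P=(\mu^{-j}\nabla^jP)_{j\ge0}$. It satisfies $|\nabla^i\mathcal J_\mu P|\le\mu^i|\mathcal J_\mu P|$.

A *bump* is a function $\omega(P,W)$ of the following form.

- $W=|\mathcal J_\mu\mathbf P|^2$ for some $\mu\le\lambda$ and some real vector polynomial $\mathbf P$ whose first coordinate is $P$.
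- $\deg W\le4R$ and $\|W\|_2\le e^{R^2}$.
- $\omega:\mathbb R^2\to[0,1]$ is supported in $[-10,10]^2$, and $\|\partial^a\omega\|_\infty\le C^{|a|+1}(a!)^2$ for all multi-indices $a$.

The last condition is called the Gevrey condition. A *coordinate bump* for a polynomial $t$ is a bump with $\mu=B^{1/4}$ and
$$\mathbf P=\big((|\nabla t|^2-1)/\delta,\ B^{-1/4}\nabla^2t,\ B^{1/10}t\big).\tag{4}$$

**Lemma 4.2.** *If $G$ is a product of at most $6R$ bumps, then $|\int G\,d(\nu-\gamma)|\le e^{-c_1R^3}$ for an absolute $c_1>0$. If one factor is a coordinate bump for $t$, the same holds for $Ge^{i\xi t}$ whenever $|\xi|\le\Omega$.*

*Proof.* Apply Fourier inversion to $\omega(a,w)e^{2w}$, and discard the frequencies larger than $R^6$. By the Gevrey condition, each bump is then uniformly within $Ce^{-c_2R^3}$ of a mixture, of total variation $O(1)$, of functions $e^{-2F}$ with
$$F=(1-i\zeta_1)W-i\zeta_2P,\qquad|\zeta_1|,|\zeta_2|\le R^6.$$
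Since $\mu/L\le R^{-7}$, we have $[W]\le4R^{-7}W$ and $[P]\le2R^{-7}\sqrt W$. Hence $[F]\le\frac12\operatorname{Re}F+1$.

For a coordinate bump, (4) gives $[t]\le L^{-1}(1+2\delta\sqrt W)$, and so
$$[\xi t/2]\le(1-3/R)J+W/2+1.$$
Therefore the sum of the exponents of all the factors satisfies the assumptions of Lemma 4.1. Its $L^2$ norm is $e^{O(R^2)}$, and the product mixture has total variation $e^{O(R)}$. ∎

### 4.2 Sign certificates and boundary layers

Fix Gevrey functions $\omega_0,\omega_1,\omega_2$ with values in $[0,1]$, chosen as follows.

- $\omega_0$ is supported in $[-1,1]$, and $\sum_{k\in\mathbb Z}\omega_0(\cdot-k)=1$.
- $\omega_1$ equals $1$ on $[-4,4]$ and is supported in $[-9,9]$.
- $\omega_2$ equals $0$ on $(-\infty,0]$ and $1$ on $[1/2,\infty)$.

Let $P$ be a nonzero real polynomial of degree at most $R$. Then $W=|\mathcal J_\lambda P|^2$ is positive everywhere. Define
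$$\tau(P)=\omega_2\big(P/\sqrt W\big)\sum_{|k|\le R^{3/2}+1}\omega_0\big(\log(W/EW)-k\big).$$
Each summand is a bump for a constant multiple of $P$. We have $0\le\tau(P)\le1_{\{P>0\}}$, and the second inequality is an equality outside the *layer*
$$\mathcal L(P)=\big\{|P|<\tfrac12\sqrt W\big\}\cup\big\{|\log(W/EW)|>R^{3/2}\big\}.$$

Suppose that, wherever $P_1,\dots,P_k$ are all nonzero, their signs determine membership in a set $T$. Summing over the sign vectors $e\in\{\pm1\}^k$ that occur in $T$, put
$$\rho(T)=\sum_e\prod_i\tau(e_iP_i).$$
Then
$$0\le\rho(T)\le1_T,\qquad\rho(T)=1_T\ \text{ outside }\textstyle\bigcup_i\mathcal L(P_i).\tag{5}$$

From now on, $z$ is standard normal and $\theta$ is an independent uniform angle in $(-\pi,\pi)$.

**Lemma 4.3.** *We have $\gamma(\mathcal L(P))\le CR^2/\lambda$. Moreover, for every Borel set $\mathcal B\subset\mathbb R^{2n}$,*
$$\Pr\big(z\in\mathcal B,\ x_\theta\in\mathcal L(P)\big)\le CR^2\lambda^{-1}\Pr(z\in\mathcal B)^{1/2}+B^{-3}.$$

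*Proof.* The second set in $\mathcal L(P)$ has measure at most $B^{-3}$, by (3) and Markov's inequality. Call the first set $\mathcal L_0$.

For a nonzero trigonometric polynomial $f$ of degree at most $R$, factorization gives
$$|f'/f|\le R+\sum_{j}|e^{i\theta}-\zeta_j|^{-1}$$
with at most $2R$ terms. Thus the set $\{|f'|>\Lambda|f|\}$ has measure $O(R^2/\Lambda)$. This extends to vector-valued $f$ by a random projection, as in Kelley and Meka (2022). Indeed, if $|u|>\Lambda|v|$ and $G$ is standard normal, then $|\langle u,G\rangle|>\frac\Lambda4|\langle v,G\rangle|$ with probability at least $1/2$.

Take $f(\theta)=(\mathcal J_\lambda P)(x_\theta)$, and let $A_\epsilon$ be the event $|f'|>\epsilon\lambda|f|$. We have shown that
$$\Pr(A_\epsilon\mid z)\le CR^2/(\epsilon\lambda).$$
On $\mathcal L_0$ we have $|\nabla\mathcal J_\lambda P|^2=\lambda^2(W-P^2)\ge\frac34\lambda^2W$. Since $y_\theta$ is standard normal and independent of $x_\theta$, (3) gives
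$$\Pr(A_\epsilon^c\mid x_\theta)\le C\epsilon\qquad\text{for }x_\theta\in\mathcal L_0.$$
Taking $\epsilon$ to be a small constant proves the first claim. Taking $\epsilon=\Pr(z\in\mathcal B)^{1/2}$ then proves the second. ∎

We write $\mathcal L=\bigcup_i\mathcal L(p_i)$, so that $\gamma(\mathcal L)\le R^{O(1)}/B$.

### 4.3 Normal coordinates

Consider a list of at most $d$ nonconstant polynomials $Q$, each of degree at most $d$ and with $\|Q\|_2=1$. For $\alpha=(Q,k)$ with an integer $|k|\le R^{3/2}/\delta+1$, put
$$t_\alpha=e^{-k\delta/2}Q,\qquad\beta_\alpha=\omega_0\big(\delta^{-1}\log|\nabla t_\alpha|^2\big)\,\omega_1(W_\alpha),$$
where $W_\alpha=|\mathcal J_{B^{1/4}}\mathbf P|^2$ with $\mathbf P$ as in (4).

Each $\beta_\alpha$ is a coordinate bump for $t_\alpha$. Here the Gevrey condition holds uniformly in $\delta$, and $\|W_\alpha\|_2\le e^{R^2}$ by hypercontractivity. Also, $\psi_Q=\sum_k\beta_{(Q,k)}\le1$. Define
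$$\chi_{(Q,k)}=\beta_{(Q,k)}\prod_{Q'\text{ before }Q}(1-\psi_{Q'}),\qquad\chi_*=1-\sum_\alpha\chi_\alpha=\prod_Q(1-\psi_Q).$$
There are $R^{O(1)}$ indices $\alpha$, and $|\nabla\chi_\alpha|\le R^{O(1)}B^{1/4}$. On the support of $\chi_\alpha$,
$$|\nabla t_\alpha|=1+O(\delta),\qquad|\nabla^2t_\alpha|\le3B^{1/4},\qquad|t_\alpha|\le3B^{-1/10}.\tag{6}$$

**Lemma 4.4.** *The list can be chosen so that $\int_{\mathcal L}\chi_*\,d\gamma$ is negligible.*

*Proof.* See Section A.2. ∎

### 4.4 Construction of the majorant

The *sign diagram* of nonzero polynomials $A_1,\dots,A_k$ in one variable is the ordered list of their sign vectors at the real zeros of $\prod_iA_i$ and on the complementary intervals.

**Lemma 4.5.** *Let $A_1,\dots,A_k$ be nonzero real polynomials in $(z,w)$, where $w\in\mathbb R$, and suppose that $k$ and the degrees are at most $D$. Then there are at most $(2D)^{O(1)}$ nonzero polynomials in $z$, of degree at most $(2D)^{O(1)}$, with the following property. Wherever none of them vanishes, their signs determine the sign diagram of the $A_i(z,\cdot)$.*

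*Proof.* See Section A.3. ∎

Put $h=1/(BR)$, and define the cells $I_l=[lh,(l+1)h]$ for $|lh|\le4B^{-1/10}$. Divide $(-\pi,\pi)$ into equal arcs, of length between $B^{-3/4}$ and $2B^{-3/4}$. Fix $\alpha$ and write $t(\theta)=t_\alpha(x_\theta)$.

For a closed arc $\mathcal A$ other than the two end arcs, let $T_{\alpha,\mathcal A,l}$ be the set of $z$ satisfying both conditions below.

1. The derivative $t'$ has no zero on $\mathcal A$.
2. In the maximal subinterval of $(-\pi,\pi)$ that contains $\mathcal A$ and has no zero of $t'$, there is no angle $\theta$ with $x_\theta\in S$ and $t(\theta)\in I_l$.

Substitute $w=\tan(\theta/2)$ and clear denominators. Membership in $T_{\alpha,\mathcal A,l}$ is then determined by two sign diagrams:

- that of the $p_i(x_\theta)$, $t-lh$, $t-(l+1)h$ and $t'$;
- that of $t'$ and the two linear functions of $w$ vanishing at the ends of $\mathcal A$.

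Lemma 4.5 supplies a family $\mathcal D_{\alpha,l}$ for the first and a family $\mathcal D_{\alpha,\mathcal A}$ for the second. We choose $C_0$ so that their sizes and degrees are at most $(2d)^{C_0}\le R$. It will be important that neither family depends on both $l$ and $\mathcal A$. Using their union in (5), define
$$\sigma_l(z)=1-\rho(T_{\alpha,\mathcal A,l})(z),$$
and put $\sigma_l=0$ for $l$ outside the stated range.

We next recall Beurling's function (Vaaler, 1985). There is an entire function $b$ of exponential type $\Omega$, with $b'$ integrable on $\mathbb R$, such that $g=b-1_{[0,\infty)}$ satisfies
$$g\ge0,\qquad\int g=\frac\pi\Omega,\qquad b(u)+b(-u)=1+K(u),\qquad K(u)=\Big(\frac{\sin(\Omega u/2)}{\Omega u/2}\Big)^2.$$
Thus $g^*=K-g$ is nonnegative, and $g^*(u)=g(-u)$ for $u\ne0$.

For $\theta\in\mathcal A$, and with $t=t(\theta)$, define
$$V_\alpha=\sum_l\sigma_l\{b(t-lh)-b(t-(l+1)h)\}+\sum_l\sigma_{l-1}(1-\sigma_l)K(t-lh).\tag{7}$$
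On the two end arcs, put $V_\alpha=1$. Summation by parts gives
$$V_\alpha=\sigma_{\lfloor t/h\rfloor}+\sum_l\big\{(1-\sigma_{l-1})\sigma_l\,g(t-lh)+\sigma_{l-1}(1-\sigma_l)\,g^*(t-lh)\big\}.\tag{8}$$
In particular, $0\le V_\alpha\le CR$. If $\chi_\alpha(x_\theta)>0$ and $x_\theta\in S$, then $z\notin T_{\alpha,\mathcal A,\lfloor t/h\rfloor}$, and hence $V_\alpha\ge1$.

Finally, let $\tau_0=1-\rho(S)-\rho(S^c)$, with $\rho$ formed from $p_1,\dots,p_s$. Then $0\le\tau_0\le1_{\mathcal L}$ and $\rho(S)+\tau_01_S=1_S$. Our majorant is
$$U=\rho(S)+\tau_0\Big(\chi_*+\sum_\alpha\chi_\alpha V_\alpha\Big),$$
where all the functions of $x$ are evaluated at $x_\theta$. It satisfies
$$U-1_S=\tau_0\Big\{\chi_*(1-1_S)+\sum_\alpha\chi_\alpha(V_\alpha-1_S)\Big\},\tag{9}$$
and every term on the right is nonnegative.

**Lemma 4.6.** *If $\nu$ matches $M$ moments, then $\nu(S)\le EU+B^{-2}$.*

*Proof.* Fix $\theta$, and regard $U$ as a function of $z_\theta\in\mathbb R^{2n}$. Bumps remain bumps under rotation, and $\nu\otimes\gamma$ matches $M$ moments.

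The kernels in (7) are mixtures, of total variation $O(1)$, of functions $e^{i\xi t_\alpha}$ with $|\xi|\le\Omega$. Expand all sums and products. Then $U$ becomes a mixture, of total variation $e^{O(R\log B)}$, of functions covered by Lemma 4.2. Each of them has at most $4R+2d$ bumps, and the factor $\beta_\alpha$ accompanies $e^{i\xi t_\alpha}$.

Hence the integrals of $U$ under $\nu\otimes\gamma$ and $\gamma\otimes\gamma$ differ by at most $B^{-2}$. Now use $U\ge1_S$ and average over $\theta$. ∎

### 4.5 The Gaussian mean of the majorant

We need to know that the level sets of $t_\alpha$ are nearly parallel to $\Sigma$ on average. Let $\nabla_\Sigma$ denote the tangential gradient.

**Lemma 4.7.** *If $\deg t\le d$ and $a>0$, then*
$$\int_{\Sigma\cap\{|t|\le a\}}|\nabla_\Sigma t|\,\varphi\,d\mathcal H^{n-1}\le Cd^3a.$$

*Proof.* See Section A.4. ∎

**Proof of Theorem 2.1.** By Lemma 4.6, it suffices to bound the mean of (9). The term with $\chi_*$ is negligible by Lemma 4.4. We treat the remaining terms in four steps.

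*Step 1: good circles.* Call $z$ *good* if both of the following hold.

- It lies outside $\mathcal L(P)$ for every $P$ in every family $\mathcal D_{\alpha,l}$ and $\mathcal D_{\alpha,\mathcal A}$.
- For every $\alpha$, the $\theta$-derivatives of $\chi_\alpha(x_\theta)$ and of $\chi_\alpha(x_\theta)t'(\theta)$ have $L^2(d\theta)$ norm at most $B^{3/10}$.

The families contain $R^{O(1)}(B^{9/10}+B^{3/4})$ polynomials in total. By Lemma 4.3, applied in $\mathbb R^{2n}$, the first condition fails with probability at most $R^{O(1)}B^{-1/10}$.

For the second condition, put $X=\chi_\alpha\nabla t_\alpha$. The two derivatives at $\theta=0$ are $\nabla\chi_\alpha\cdot y$ and $y^\top(\nabla X)y-x\cdot X$. Gaussian integration by parts bounds their second moments by $E|\nabla\chi_\alpha|^2$ and $E|X|^2+3E|\nabla X|^2$, respectively. By (6), both are at most $R^{O(1)}B^{1/2}$. Rotation invariance and Markov's inequality again give failure probability at most $R^{O(1)}B^{-1/10}$.

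Since $\tau_0\le1_{\mathcal L}$ and $V_\alpha\le CR$, the second part of Lemma 4.3 shows that the circles which are not good contribute at most $R^{O(1)}B^{-1-1/20}$. This is negligible.

*Step 2: regular angles.* Put $\epsilon_0=B^{-1/100}$. Call $\theta$ *regular* for $\alpha$ if
$$\chi_\alpha(x_\theta)\ge\epsilon_0,\qquad|t'(\theta)|\ge\epsilon_0,\qquad|\theta|\le\pi-10B^{-3/4}.$$
Given $x_\theta$ in the support of $\chi_\alpha$, the variable $t'(\theta)$ is normal with variance $1+O(\delta)$, and $\theta$ is uniform. Hence the irregular angles contribute at most $R^{O(1)}\epsilon_0\,\gamma(\mathcal L)$, which is negligible.

Let $z$ be good and $\theta$ regular. By the Cauchy–Schwarz inequality, $\chi_\alpha$ and $\chi_\alpha t'$ change by $O(B^{3/10-3/8})$ within distance $8B^{-3/4}$ of $\theta$. Therefore
$$\chi_\alpha\text{ and }t'\text{ are constant up to a factor }1+O(B^{-1/20})\text{ within distance }8B^{-3/4}\text{ of }\theta.\tag{10}$$
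In particular, $t'$ has no zero on the arc containing $\theta$.

Let $H$ be the set of values $t(\theta')$ for which $x_{\theta'}\in S$ and $\theta'$ lies in the maximal interval of condition 2. By (5), $\sigma_l$ equals $1$ if $H$ meets $I_l$, and equals $0$ otherwise, for all $l$ in range.

*Step 3: charging the steps to exits.* Since $g,g^*\le K$, the terms of (8) with $|lh-t|>B^{-4/5}$ sum to $O(RB^{-1/5})$. After multiplication by $\tau_0$, their mean is negligible.

Consider one of the other terms. If $\sigma_{l-1}=0$ and $\sigma_l=1$, then $\inf(H\cap I_l)$ is the value of $t$ at an exit pointing toward smaller $t$. If $\sigma_{l-1}=1$ and $\sigma_l=0$, then $\sup(H\cap I_{l-1})$ is the value of $t$ at an exit pointing toward larger $t$. In both cases this value is within $h$ of $lh$. Distinct terms give distinct exits, and by (10) these exits lie within $B^{-3/4}$ of $\theta$.

Also, if $\sigma_{\lfloor t/h\rfloor}=1$ and $x_\theta\notin S$, then almost surely there is such an exit whose value is within $h$ of $t$.

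Put
$$\bar g(u)=\sup_{|v|\le h}g(u+v)+1_{[-h,h]}(u).$$
Apart from the discarded terms, we have shown that almost surely
$$V_\alpha-1_S\le\sum_{\text{exits }\theta_j:\ |\theta_j-\theta|\le B^{-3/4}}\bar g\big(\pm\{t(\theta)-t(\theta_j)\}\big).$$
The sign depends only on the direction of the exit and on the sign of $t'(\theta_j)$. Since $g$ has total variation $O(1)$,
$$\int\bar g\le\pi/\Omega+O(h)=\{1+O(1/R)\}\,\pi/\sqrt{2M}.$$

*Step 4: integration along the circle.* Use $\tau_0\le1$, multiply the last bound on $V_\alpha-1_S$ by $\chi_\alpha$, and integrate over the regular angles. Near each exit that contributes, (10) allows the change of variable from $\theta$ to $t$. Up to negligible terms, the mean of (9) is therefore at most
$$\{1+O(1/R)\}\frac{\pi}{\sqrt{2M}}\cdot\frac1{2\pi}E\sum_{\rm exits}\psi(z_{\theta_j}),\qquad\psi(x,y)=\sum_\alpha\chi_\alpha(x)\frac{1\{|\nabla t_\alpha\cdot y|\ge\epsilon_0/2\}}{|\nabla t_\alpha\cdot y|}.$$

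Decompose $\mathbf n$ into its components parallel and orthogonal to $\nabla t_\alpha$. The orthogonal component has length $|\nabla_\Sigma t_\alpha|/|\nabla t_\alpha|$, and so
$$E_y\big[|\mathbf n\cdot y|\,\psi\big]\le\sum_\alpha\chi_\alpha\big\{1+O(\delta)+C|\nabla_\Sigma t_\alpha|\log B\big\}.$$
By (2), (6) and Lemma 4.7,
$$\frac1{2\pi}E\sum_{\rm exits}\psi(z_{\theta_j})\le\{1+O(\delta)\}\Gamma(S)+R^{O(1)}B^{-1/10}.$$
Since $\Gamma(S)\le d\le\sqrt R$, we conclude that
$$EU-\gamma(S)\le\frac{\pi\Gamma(S)}{\sqrt{2M}}+O\big(B^{-1}R^{-1/2}\big).$$
This proves the theorem. ∎

## 5. Asymptotic theory for a fixed region

In this section, $S$ and $n$ are fixed, and constants may depend on them. Fix $0<\eta<1$, and put $\ell=\pi/\{(1+\eta)\sqrt m\}$. We first show that lattice sums of spacing $\ell$ are accurate for nonnegative polynomials.

**Lemma 5.1.** *Let $q\ge0$ be a polynomial on $\mathbb R$ of degree at most $M$, and put $f=q\varphi$. For $\omega$ in a bounded subset of $C_c^\infty(\mathbb R)$, and uniformly in $a\in\mathbb R$,*
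$$\ell\sum_{j\in\mathbb Z}(f\omega)(a+j\ell)=\int f\omega+O(M^{-1})\int f.$$

*Proof.* Write $q=|r|^2$ with $\deg r\le m$. Then $u=r\sqrt\varphi$ lies in the span of the first $m+1$ Hermite functions. The Hermite recurrences give $\|u^{(k)}\|_2\le(m+k)^{k/2}\|u\|_2$ in Lebesgue norm. Hence
$$\|f^{(k)}\|_1\le2^k(m+k)^{k/2}\int f.$$
Take $k=\lfloor\eta m/2\rfloor$. For $|\xi|\ge2(1+\eta/2)\sqrt m$, the Fourier transform of $f$ is at most $(2\sqrt{m+k}/|\xi|)^k\int f$, which is exponentially small.

Since $\hat\omega$ decays rapidly, the Fourier transform of $f\omega$ is $O(|\xi|^{-2})\int f$ for $|\xi|\ge2\pi/\ell$. The claim follows by Poisson summation. ∎

**Proof of Theorem 2.2.** Theorem 2.1 gives the upper limit. For the lower limit, we use (1). Let $Q\ge1_S$ have degree at most $M$; we may assume that $\int Q\,d\gamma\le1$. By continuity, $Q\ge1_{\bar S}$.

Take a point of $\Sigma$, with unit normal $e$. Take a small cylinder around it in which $\Sigma$ is a graph over $e^\perp$, the sign vector is constant on the graph and on each side, and $|\mathbf n\cdot e|\ge1-\eta$. Let $\omega\ge0$ be smooth and supported in this cylinder.

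On each line parallel to $e$, consider the lattice of spacing $\ell$ through the crossing point $a\in\Sigma$. The trapezoidal rule gives
$$\ell\sum_{\rm lattice}Q\varphi\omega\ \ge\ \ell\sum_{\rm lattice}1_{\bar S}\,\varphi\omega=\int_{\rm line}1_S\,\varphi\omega+\frac\ell2(N\varphi\omega)(a)+O(\ell^2).$$
Apply Lemma 5.1 on each line and integrate over $e^\perp$. We obtain
$$\int(Q-1_S)\,\omega\,d\gamma\ge(1-\eta)\frac\ell2\int_\Sigma N\varphi\omega\,d\mathcal H^{n-1}-O(M^{-1}).$$

Any compact subset of $\Sigma$ admits finitely many such functions $\omega$ whose sum equals $1$ on it and is at most $1$ everywhere. Add the corresponding inequalities, and use $Q-1_S\ge0$. Exhausting $\Sigma$ by compact sets gives
$$\liminf_{M\to\infty}\sqrt M\,\mathcal E_M(S)\ge\frac{1-\eta}{1+\eta}\cdot\frac\pi{\sqrt2}\,\Gamma(S).$$
Finally, let $\eta\to0$. ∎

## 6. Concluding Remarks

The upper bound is uniform in the dimension, but the lower bound is proved only for a fixed region. We do not claim that the convergence in Theorem 2.2 is uniform.

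Some restriction on the complexity is necessary, as the cubature example shows. We have not tried to optimize the exponent $c$, which is very small. In particular, the additive term in Corollary 2.3 means that we do not settle the conjecture of Kane (2011a) that $O(d^2/\epsilon^2)$-wise independence suffices for a single polynomial inequality for all $\epsilon$. When $\epsilon$ is a constant, the bound of Diakonikolas and Kane (2026) is better than ours.

Our argument relies on the rotation invariance of the normal distribution. An analogue for the discrete cube is left for future work.

## Supplementary Material

## A. Proofs for the dimension-free theory

### A.1 Proof of Lemma 4.1

Put $D=4R$ and $u_s=e^{-sF}$ for $0\le s\le1$. Submultiplicativity gives
$$|u_s|+[u_s]\le\exp(-s\operatorname{Re}F+s[F])\le e^{(1-1/R)J}.$$
Since $J!\le e\sqrt J(J/e)^J$ and $L=\sqrt m/J$, it follows that
$$|\nabla^Ju_s|\le e\sqrt J\,m^{J/2}e^{-R^3}.$$

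In $\|\nabla^Ju\|_2^2$, the Hermite component of degree $k$ has weight $k(k-1)\cdots(k-J+1)$. For $k>m-2D$, this weight is at least $m^J/2$, because $J(J+2D)\le m/2$. Write $u_s=u_s'+u_s''$, where $u_s'$ is the projection of $u_s$ onto the degrees at most $m-2D$. Then
$$\|u_s''\|_2\le\epsilon:=4\sqrt J\,e^{-R^3}.$$

For a polynomial $v$ of degree at most $m$, Hölder's inequality and hypercontractivity give
$$\|Fv\|_2\le\|F\|_{2m+2}\|v\|_{2+2/m}\le A\|v\|_2,\qquad A=e(2m+1)^{D/2}\|F\|_2.$$

Let $\Pi$ be the projection onto the degrees at most $m-D$, and put $v_s=\Pi u_s$. Then $v_0=1$ and
$$\partial_sv_s=-Fv_s+r_s,\qquad r_s=F\Pi u_s-\Pi(Fu_s)=F\Pi u_s''-\Pi(Fu_s'').$$
The polynomial $r_s$ has degree at most $m$. The bound on $\|Fv\|_2$ and its adjoint form give $\|r_s\|_2\le2A\epsilon$. By moment matching, the same bound holds in $L^2(\nu)$.

Solving the differential equation at each point gives
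$$v_1-e^{-F}=\int_0^1e^{-(1-s)F}r_s\,ds.$$
Since $\operatorname{Re}F\ge0$, the left side has norm at most $2A\epsilon$ in both $L^2(\nu)$ and $L^2(\gamma)$. The functions $v_1$ and $e^{-F}$ have norm at most $1$ in both spaces, and $\int v_1^2\,d\nu=\int v_1^2\,d\gamma$. Therefore $|\int e^{-2F}d(\nu-\gamma)|\le8A\epsilon$. ∎

### A.2 Proof of Lemma 4.4

For each $i$ and each $1\le r\le\deg p_i$, let $Q_{i,r}=\langle\nabla^{r-1}p_i,G_{i,r}\rangle$, where the $G_{i,r}$ are independent standard normal tensors. These polynomials are almost surely nonconstant. After normalization, they form our list.

Fix $x$ with $|p_i|<\frac12|\mathcal J_\lambda p_i|$, and let $r$ maximize $B^{-j/5}|\nabla^jp_i(x)|$ over $j\ge0$. Since $B^{1/5}$ is much smaller than $\lambda$, we have $r\ge1$. Before normalization, $Q=Q_{i,r}$ satisfies, for all $j\ge0$,
$$E_G|\nabla^jQ(x)|^2=|\nabla^{r-1+j}p_i(x)|^2\le B^{2(j-1)/5}|\nabla^rp_i(x)|^2.$$

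Put $\epsilon=B^{-1/200}$. By (3) and Markov's inequality, with probability $1-O(\epsilon)$ over $G$,
$$|\nabla Q|\ge\epsilon|\nabla^rp_i|,\qquad\sum_jB^{-2(j-1)/5}|\nabla^jQ|^2\le\frac{d+1}{\epsilon}|\nabla^rp_i|^2.$$
On this event,
$$|\nabla^jQ(x)|\le B^{1/100+(j-1)/5}\,|\nabla Q(x)|\qquad(j\ge0),\tag{A.1}$$
and this inequality is unaffected by the normalization.

Suppose that (A.1) holds and that $|\log|\nabla t_\alpha(x)|^2|\le\delta$, where $\alpha=(Q,k)$. The first coordinate of (4) is then at most $3/2$ in absolute value. Its $j$th derivative, divided by $B^{j/4}$, is at most $2^{j+1}\delta^{-1}B^{1/50-j/20}$ for $j\ge1$. By (A.1), the other two components of (4) contribute $o(1)$ to $W_\alpha$. Hence $W_\alpha(x)\le4$. It follows that $\psi_Q(x)=1$, provided that $|\log|\nabla Q(x)|^2|\le R^{3/2}$.

Since (A.1) implies $|Q|\le|\nabla Q|$, this last condition can fail only if $Q^2<e^{-R^{3/2}}$ or $|\nabla Q|^2>e^{R^{3/2}}$. For every normalized $Q$, that set has measure at most $B^{-3}$, by (3) and Markov's inequality. The second set in the definition of each $\mathcal L(p_i)$ also has measure at most $B^{-3}$. Therefore
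$$E_G\int_{\mathcal L}\chi_*\,d\gamma\le C\epsilon\,\gamma(\mathcal L)+2dB^{-3},$$
which is negligible. We fix a realization of the tensors that attains this bound. ∎

### A.3 Proof of Lemma 4.5

We use Thom encodings and Hermite's quadratic form (Basu, Pollack and Roy, 2006, Chapters 2 and 4). The only additional point is to choose the queries independently of $z$.

Include in the family the leading coefficients of the $A_i$ in $w$. The degrees in $w$ are then constant wherever the family does not vanish. Let $A=\prod_iA_i$ have degree $D'$ in $w$. The case $D'=0$ is immediate.

Let $Q_1,\dots,Q_q$ be all the $w$-derivatives, of all orders including zero, of $A$ and of the $A_i$. By Thom's lemma, the sign vectors of $(Q_1,\dots,Q_q)$ at distinct real zeros of $A$ are distinct, and they determine the order of these zeros. They also determine the sign of each $A_i$ on the adjacent intervals, through its first nonzero derivative. If $A$ has no real zero, the leading coefficients determine the diagram.

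For all sufficiently small $\epsilon>0$, the signs of $Q_j+\epsilon$ and $Q_j-\epsilon$ at these zeros are nonzero and encode the sign of $Q_j$. Thus it suffices to determine a set $Y\subset\{\pm1\}^{2q}$ with $|Y|\le D'$.

For two distinct such sets, $1_Y-1_{Y'}$ has at most $2D'$ nonzero values. By Parseval's identity and the bound of each Walsh coefficient by the $\ell^1$ norm, a fraction at least $1/(2D')$ of its Walsh coefficients are nonzero. There are $2^{O(qD')}$ pairs $(Y,Y')$. Choosing subsets at random, we obtain a fixed collection of $O(qD'^2)$ subsets $T\subset\{1,\dots,2q\}$ such that the numbers
$$\sum_{e\in Y}\prod_{j\in T}e_j=\sum_{w\in\mathbb R:\ A(w)=0}\operatorname{sgn}Q_T(w)$$
determine $Y$. Here $Q_T$ is the corresponding product of factors $Q_j\pm\epsilon$.

By Hermite's theorem, the last sum is the signature of the matrix
$$\Big(\sum_wQ_T(w)\,w^{i+j}\Big)_{0\le i,j<D'},$$
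where $w$ runs over the complex zeros of $A$ with multiplicity. After multiplication by an even power of the leading coefficient of $A$, the entries are polynomials in $(z,\epsilon)$ of degree $(2D)^{O(1)}$.

By Descartes' rule, the signature is determined by the signs of the coefficients of the characteristic polynomial. For small $\epsilon$, these signs are determined by the signs of their coefficients as polynomials in $\epsilon$. We add to the family all of the latter that are not identically zero in $z$. Their number and their degrees are $(2D)^{O(1)}$. ∎

### A.4 Proof of Lemma 4.7

There is nothing to prove if $n=1$. Otherwise, by the coarea formula and Sard's theorem, it suffices to show that
$$\int_{\Sigma\cap\{t=u\}}\varphi\,d\mathcal H^{n-2}\le Cd^3$$
for every regular value $u$ of $t|_\Sigma$.

Let $X_0,X_1,X_2$ be independent standard normal vectors in $\mathbb R^n$, and consider the map $v\mapsto\sum_iv_iX_i$ on the unit sphere of $\mathbb R^3$. At each point of the sphere, its value and its derivatives in two orthonormal tangent directions are independent standard normal vectors. By the Kac–Rice formula, the integral above is an absolute constant times the expected number of transversal intersections of this map with $\Sigma\cap\{t=u\}$.

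Each such intersection is an isolated point of the real algebraic subset of $\mathbb R^3$ given by
$$p_1\cdots p_s=0,\qquad t=u,\qquad|v|^2=1.$$
These equations have degree at most $k=\max(d,2)$. By Milnor (1964), the set has at most $k(2k-1)^2$ connected components. ∎
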